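\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\Gal}{{\textnormal{Gal}}}
\newcommand{\End}{{\textnormal{End}}}
\newcommand{\Spec}{{\textnormal{Spec}\,}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\title{On the isomorphism type of Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

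\begin{document}

\begin{abstract}
For a finite complex reflection group $W$, we study how the Hecke algebra of $W$ depends on its parameters. We show that over an algebraically closed field of any characteristic it is determined, up to isomorphism, by the multiplicative relations among the parameters, and that only finitely many isomorphism classes occur. For a Weyl group, we show that the Iwahori-Hecke algebra over $\bbZ_\ell$ depends only on the closed subgroup generated by $q$. If $\ell$ is odd and $q \equiv 1 \bmod \ell$, it is isomorphic to the group algebra, even when $\ell$ divides $|W|$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

\subsubsection{The dependence on the parameter}

Let $W$ be a finite Coxeter group, $R$ a commutative ring and $q \in R^\times$. The \emph{Iwahori-Hecke algebra} $H_R(W,q)$ has generators $T_s$, subject to the braid relations and to $$(T_s - q)(T_s + 1) = 0.$$ When $R$ is a field, one expects its representation theory to see only the multiplicative order of $q$. Automorphisms of the coefficient field do not explain this. They give only semilinear isomorphisms, and over $\bbF_p$ they give nothing: for instance, $2$ and $4$ both have order $3$ in $\bbF_7$.

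\medskip

For symmetric groups, Mathas conjectured that the decomposition numbers depend only on the order of $q$ and on the characteristic (\cite[Conjecture 6.38]{Mat}). Brundan and Kleshchev showed that this is true of the algebra itself (\cite[\S 6]{BrKl}, see also \cite{Rou}), by identifying it with a cyclotomic quiver Hecke algebra, whose presentation does not involve $q$. There are versions for the groups $G(r,p,n)$ (\cite{BrKl}, \cite{Ros}, and \cite{DiMa} for the separation of unrelated parameters) and for $q$-Schur algebras (\cite{StWe}). These results rest on affine Hecke algebras of type $A$. In exceptional types many decomposition matrices have been computed (see \cite{GeMu}), but as far as we know the isomorphism problem has remained open.

\medskip

Here we solve it for all finite real or complex reflection groups, all parameters and all characteristics.

\subsubsection{Tits' deformation theorem}

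Let $G$ be a split reductive group over $\bbF_q$, with Weyl group $W$. Then $H_R(W,q)$ is the endomorphism algebra of the permutation module of $G(\bbF_q)$ on its flag variety. By a theorem of Tits, $H_\bbC(W,q) \cong \bbC W$ (see \cite[\S 7.4]{GePf}, and \cite{Lu} for an explicit isomorphism).

\medskip

For modular representation theory one wants $R = \bbZ_\ell$. If $\ell$ divides $q-1$ but not $|W|$, then $H_{\bbZ_\ell}(W,q) \cong \bbZ_\ell W$, because the separable algebra $\bbF_\ell W$ has only one lift. This argument is not available when $\ell$ divides $|W|$. We will see that for odd $\ell$ the conclusion holds anyway.

\medskip

For general $q$, recall the theorem of Broto, M{\o}ller and Oliver (\cite{BrMoOl}), that the $\ell$-fusion system of $G(\bbF_q)$ depends only on the closed subgroup of $\bbZ_\ell^\times$ generated by $q$. We prove the corresponding statement for Hecke algebras. We make no claim about the full blocks of $G(\bbF_q)$.

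\subsubsection{The Galois action on braid groups}

The braid group of $W$ is the fundamental group of a variety defined over a number field. Hence a Galois group acts on its profinite completion, and it sends each generator to a conjugate of a power of itself. Over a finite ring, the Hecke algebra is a quotient of the group algebra of this completion. One obtains isomorphisms which are \emph{linear}, and which nevertheless raise the parameters to a power. All our results are derived from these.

\medskip

The tools have a history. For the Galois action on braid groups see \cite{Dr} and \cite{Ih}; its effect on generic representations of Hecke algebras is studied in \cite{Mar}. Galois symmetry is used to prove that special loci in a torus are torsion cosets in \cite{Si} and \cite{EsKe}. In section \ref{sec proof} we split a filtration by the eigenvalues of a Galois element, as in \cite{Dr}, and we bound the resulting denominators in the way Litt does for $\ell$-adic group rings in \cite{Li}.

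\subsection{The results in short}

Let $W$ be a finite complex reflection group, and let $H_R(u)$ be its Hecke algebra over $R$ with parameters $u$. To $W$ we attach a positive integer $c$, which is $1$ for Coxeter groups (see subsection \ref{subsec group}). We prove:

\begin{itemize}

\item (theorem \ref{thm twist}) If $R$ is a profinite ring, then $H_R(u^\lambda) \cong H_R(u)$ for every $\lambda \in \wh{\bbZ}^\times$ congruent to $1$ modulo $c$.

\medskip

\item (theorem \ref{thm fields}) If $k$ is an algebraically closed field, then $H_k(u)$ is determined up to isomorphism by the relations of the form ``a monomial in the parameters equals a given $c$-th root of unity". The isomorphism class is constant along the strata of a finite arrangement of torsion cosets, and the number of classes is bounded independently of $k$. This is deduced from the previous item by specializing to finite fields.

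\medskip

\item (corollary \ref{cor prime field}, proposition \ref{prp schur}) Every Iwahori-Hecke algebra of a finite Coxeter group over an algebraically closed field of characteristic $p$ is defined over $\bbF_p$. The first two items hold also for the $q$-Schur algebras of all Weyl groups.

\medskip

\item (theorem \ref{thm tits}) Tits' theorem holds integrally, on a disc whose radius is the same for all Weyl groups: if $\calO$ is the ring of integers of a finite extension of $\bbQ_\ell$, $\ell$ is odd and $v(q-1) > \ell/(\ell-1)^2$, then $H_\calO(W,q) \cong \calO W$. There are versions for $\ell = 2$, for unequal parameters and for complex reflection groups.

\medskip

\item (proposition \ref{prp classification}) As an application, for odd $\ell$ we determine exactly when two elements of $\bbZ_\ell^\times$ give isomorphic Iwahori-Hecke algebras for all Weyl groups.

\end{itemize}

\section{Notations and conventions}

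\subsection{Rings}

Coefficient rings are commutative, and isomorphisms of algebras are linear over the coefficient ring unless we say otherwise. A \emph{profinite ring} is an inverse limit of finite rings; its group of units is profinite. For an element $g$ of a profinite group and $\lambda \in \wh{\bbZ}$, the power $g^\lambda$ is defined by continuity. Tuples are raised to powers entry by entry. We set $$\Lambda_c := \{ \lambda \in \wh{\bbZ}^\times \ | \ \lambda \equiv 1 \bmod c \}.$$ The valuation $v$ on an extension of $\bbQ_\ell$ is normalized by $v(\ell) = 1$.

\subsection{The group}\label{subsec group}

We fix a finite complex reflection group $W \subset GL(V)$. The quotient $Y := V/W$ is an affine space. For a $W$-orbit $C$ of reflecting hyperplanes, we denote by $D_C \subset Y$ its image, which is an irreducible hypersurface, and by $e_C$ the order of the pointwise stabilizer of a hyperplane in $C$. We set $$D := \bigcup_C D_C, \qquad X := Y - D, \qquad B := \pi_1(X(\bbC), x).$$ The group $B$ is the \emph{braid group}. The positive meridians around $D_C$ form a conjugacy class in $B$, and we choose an element $\gamma_C$ in it. The kernel of the surjection $B \to W$ is normally generated by the elements $\gamma_C^{e_C}$ (see \cite[\S 2]{BrMaRo}).

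\medskip

We fix a positive integer $c$ and an identification $Y \cong \bbA^n$ such that every $D_C$ is defined over $K := \bbQ(\mu_c)$, and we take $x \in X(K)$. If $W$ is realized by matrices with entries in $\bbQ(\mu_f)$, which is always so for some $f$, one can take $c = f$ and the $K$-structure on $Y$ induced from $V$.

\medskip

For Coxeter groups we take $c = 1$. This is clearly possible for Weyl groups. For the dihedral group of order $2m$, the equation of $D$ is $y_2^2 = 4y_1^m$, and its components are defined over $\bbQ$. In types $H_3$ and $H_4$ the hypersurface $D$ is irreducible. It is defined over $\bbQ$ because, in suitable coordinates, the fundamental invariants can be chosen with rational coefficients (\cite{MaMi}).

\subsection{Hecke algebras}

Let $u = (u_{C,j})$, where $0 \leq j < e_C$, be a tuple of units of a ring $R$. The \emph{Hecke algebra} $H_R(u)$ is the quotient of $R[B]$ by the relations $$\prod_{j} (\gamma_C - u_{C,j}) = 0$$ (\cite[\S 4]{BrMaRo}). Its formation commutes with base change. We use the theorem that \emph{$H_R(u)$ is a free $R$-module of rank $|W|$}. This is classical for Coxeter groups. In general it was conjectured in \cite{BrMaRo} and proved by many authors; see \cite{Ts} for the last cases and for references.

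\medskip

Suppose that $W$ is a Coxeter group, with set of simple reflections $\Sigma$. Then $B$ is the Artin group (\cite{Bri}). For $u_C = (q_C, -1)$ we get the Iwahori-Hecke algebra with parameters $q = (q_C)$, which we denote by $H_R(W,q)$. For $I \subset \Sigma$ we have the parabolic subgroup $B_I \subset B$ and the parabolic subalgebra $H_R(W_I,q)$, which is spanned by the image of $B_I$. We denote by $\epsilon_q : H_R(W,q) \to R$ the character given by $\gamma_C \mapsto q_C$.

\section{The Galois action on the braid group}

This section collects the three properties of the Galois action that will be needed. All of them are standard.

\subsection{The definition}

Let $\wh{B}$ be the profinite completion of $B$, and let $\Gal_K := \Gal(\bar{K}/K)$. By \cite[Expos\'es IX, XII, XIII]{SGA1}, one has $\wh{B} \cong \pi_1^{et}(X_{\bar K}, x)$, and the rational point $x$ gives a decomposition $$\pi_1^{et}(X_K, x) \cong \wh{B} \rtimes \Gal_K.$$ Thus $\Gal_K$ acts on $\wh{B}$ by continuous automorphisms. We denote by $\chi : \Gal_K \to \wh{\bbZ}^\times$ the cyclotomic character. Its image is $\Lambda_c$.

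\subsection{Meridians}

\begin{lemma}\label{lem meridian}
For $\sigma \in \Gal_K$, the element $\sigma(\gamma_C)$ is conjugate in $\wh{B}$ to $\gamma_C^{\chi(\sigma)}$.
\end{lemma}

\begin{proof}
Recall the branch cycle lemma (\cite{Fr}, see also \cite{Ih}): if $S \subset \bbA^1(\bar K)$ is finite and Galois-stable, then in the geometric fundamental group of $\bbA^1 - S$, based at a $K$-point, $\sigma$ sends a meridian around $s \in S$ to a conjugate of the $\chi(\sigma)$-th power of a meridian around $\sigma(s)$.

\medskip

Since $x \notin D$, a general line $L \subset Y$ through $x$ meets every $D_C$, and meets $D$ transversally at smooth points. We can choose $L$ to be defined over $K$. A meridian in $L$ around a point of $L \cap D_C$ maps to a conjugate of $\gamma_C$. The set $L \cap D_C$ is Galois-stable, and the map on fundamental groups induced by $L \cap X \to X$ is Galois-equivariant. The lemma follows.
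\end{proof}

\begin{lemma}\label{lem trivial on W}
Suppose that $W \subset GL_n(K)$, that $Y$ has the induced $K$-structure, and that $x$ is the image of a $K$-point of $V$. Then $b$ and $\sigma(b)$ have the same image in $W$, for all $b \in \wh{B}$ and $\sigma \in \Gal_K$.
\end{lemma}

\begin{proof}
The preimage of $X_K$ in $V_K$ is a torsor under the constant group $W$, and it has a rational point over $x$. Hence $\wh{B} \to W$ extends to a homomorphism $\wh{B} \rtimes \Gal_K \to W$ which is trivial on $\Gal_K$.
\end{proof}

\subsection{Parabolic subgroups}

\begin{lemma}\label{lem parabolic}
Let $W$ be a Weyl group with its usual $\bbQ$-structure, and let $x$ be the image of a rational point of the dominant chamber. For $I \subset \Sigma$, let $\bar{B}_I \subset \wh{B}$ be the closure of the image of $B_I$. Then $\sigma(\bar{B}_I)$ is conjugate to $\bar{B}_I$ for every $\sigma \in \Gal_\bbQ$.
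\end{lemma}

\begin{proof}
Choose a rational point of the closed chamber with stabilizer $W_I$, and let $y \in Y(\bbQ)$ be its image. Let $U \subset Y(\bbC)$ be the image of a small ball around this point. By \cite{Bri}, applied to $W_I$, the image of $\pi_1(U - D)$ in $B$ is $B_I$.

\medskip

Let $\Gamma$ be a finite quotient of $B$, and let $Y_\Gamma$ be the normalization of $Y_{\bar{\bbQ}}$ in the corresponding cover of $X_{\bar{\bbQ}}$. A connected normal complex space stays connected after removing a hypersurface. Therefore, for small $U$, the points of $Y_\Gamma$ over $y$ correspond to the components of the cover over $U - D$, that is, to the cosets in $\Gamma$ of the image of $B_I$. Hence the fiber of $\wt{Y} := \varprojlim Y_\Gamma$ over $y$ is the $\wh{B}$-set $\wh{B}/\bar{B}_I$.

\medskip

The group $\wh{B} \rtimes \Gal_\bbQ$ acts on $\wt{Y}$, and it preserves this fiber because $y$ is rational. So $\sigma$ takes the stabilizer in $\wh{B}$ of one point of the fiber to the stabilizer of another.
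\end{proof}

\section{Families of algebras over a torus}\label{sec families}

Here we show that a family of algebras which is invariant under power maps over finite fields is rigid over every algebraically closed field. Reflection groups play no role in this section.

\subsection{Twistable families}

Let $M$ be a free abelian group of finite rank, and let $\bbT := \Spec \bbZ[M]$. We regard $u \in \bbT(R)$ as a homomorphism $M \to R^\times$. Let $\calA$ be a $\bbZ[M]$-algebra which is free of finite rank as a module. We denote by $\calA(u)$ the $R$-algebra obtained by specializing at $u$.

\begin{definition}
The family $\calA$ is \emph{$c$-twistable} if $\calA(u) \cong \calA(u^\lambda)$ for every finite field $F$, every $u \in \bbT(F)$ and every $\lambda \in \Lambda_c$.
\end{definition}

For the rest of the section, $\calA$ is $c$-twistable and $k$ is an algebraically closed field. For $u, u' \in \bbT(k)$ we write $u \sim u'$ if $\calA(u) \cong \calA(u')$, and we denote by $[u]$ the equivalence class of $u$.

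\medskip

The isomorphisms between the two pullbacks of $\calA$ to $\bbT \times \bbT$ form a scheme of finite type over $\bbT \times \bbT$. By Chevalley's theorem, its image $E$ is constructible. One has $u \sim u'$ if and only if $(u,u')$ lies in $E$. In particular the classes $[u]$ are constructible, and the relation $\sim$ is not affected by passing to a larger algebraically closed field.

\begin{lemma}\label{lem powers}
For $u \in \bbT(k)$ there exists a positive integer $n_0$ such that $u \sim u^m$ for every positive integer $m$ which is prime to $n_0$ and congruent to $1$ modulo $c$.
\end{lemma}

\begin{proof}
Let $A \subset k$ be the subring generated by $u(M)$, let $L$ be its fraction field, and let $L_0$ be the algebraic closure of the prime field in $L$. If $L_0$ is a finite field of characteristic $p$, set $g := |L_0|$ and $n_0 := p(g-1)$. If $L_0$ is a number field, set $g := -1$ and $n_0 := 2\,|\textnormal{disc}(L_0)|$.

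\medskip

Let $m$ be as in the statement. In both cases $g - 1$ is prime to $m$, and the class of $g$ lies in $$\Gal(L(\mu_m)/L) = \Gal(L_0(\mu_m)/L_0) \subset (\bbZ/m)^\times.$$ Hence the closed points of $\Spec A$ whose residue field $F$ satisfies $|F| \equiv g \bmod m$ are Zariski dense. This is clear if $A$ is finite, and otherwise it follows from Chebotarev's theorem for schemes of finite type over $\bbZ$ (\cite[Chapter 9]{Se}).

\medskip

At such a point, $m$ is prime to $c \cdot |F^\times|$. So there exists $\lambda \in \wh{\bbZ}^\times$ congruent to $m$ modulo $c \cdot |F^\times|$. Then $\lambda \in \Lambda_c$, and the image $\bar{u} \in \bbT(F)$ of $u$ satisfies $\bar{u}^m = \bar{u}^\lambda$. Thus the preimage of $E$ under $$(u,u^m) : \Spec A \to \bbT \times \bbT$$ is dense. Being constructible, it contains the generic point.
\end{proof}

\subsection{Torsion cosets}

A \emph{torsion coset} is a translate of a subtorus of $\bbT_k$ by a point of finite order. It is irreducible, and it is defined over the algebraic closure $k_0$ of the prime field. For $u \in \bbT(k)$ we set $$M_u := \{ a \in M \ | \ u(a) \textnormal{ is a root of unity} \}, \qquad Z(u) := \{ z \in \bbT(k) \ | \ z|_{M_u} = u|_{M_u} \}.$$ The group $M/M_u$ is torsion-free, and $Z(u)$ is the smallest torsion coset containing $u$.

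\begin{lemma}\label{lem dense}
The class $[u]$ contains a dense open subset of $Z(u)$. In particular, if $Z(u) = Z(u')$ then $u \sim u'$.
\end{lemma}

\begin{proof}
Let $n$ be a common multiple of $c$, of the order of the finite group $u(M_u)$, and of the integer $n_0$ of lemma \ref{lem powers}. Let $S$ be the subtorus with character group $M/M_u$, so that $Z(u) = uS$. Then $u^n \in S$, and distinct characters of $S$ take distinct values at $u^n$. By linear independence of characters, the points $u^{nj}$, $j \geq 0$, are Zariski dense in $S$. So the points $u^{1+nj}$ are dense in $Z(u)$. They lie in $[u]$ by lemma \ref{lem powers}, and $[u]$ is constructible. The second assertion follows since $Z(u)$ is irreducible.
\end{proof}

\begin{lemma}\label{lem strata}
Every torsion coset $Z$ contains finitely many torsion cosets $Z_1, \ldots, Z_r \neq Z$ such that all points of $Z - \bigcup_i Z_i$ are equivalent.
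\end{lemma}

\begin{proof}
We may assume that $k$ has infinite transcendence degree over $k_0$. Let $\eta \in Z$ be generic over $k_0$. Then $Z(\eta) = Z$, so by lemma \ref{lem dense} the closure $Z'$ of $Z - [\eta]$ is different from $Z$. It is enough to show that every irreducible component $Z''$ of $Z'$ is a torsion coset.

\medskip

The constructible set $Z - [\eta]$ contains a dense open subset of $Z''$. Choose in this subset a point $\xi$ which is generic in $Z''$ over a finitely generated extension of $k_0$ over which $Z''$ is defined. Since $Z(\xi)$ is closed, defined over $k_0$ and contains $\xi$, one has $Z'' \subset Z(\xi)$.

\medskip

On the other hand, $Z(\xi) \subset Z$ and $[\xi] \neq [\eta]$, so that $[\xi] \cap Z(\xi) \subset Z - [\eta]$. Taking closures and using lemma \ref{lem dense}, we get $Z(\xi) \subset Z'$. As $Z(\xi)$ is irreducible and $Z''$ is a component of $Z'$, they are equal.
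\end{proof}

\subsection{Rigidity}

\begin{definition}\label{def relations}
Two points $u, u' \in \bbT(k)$ \emph{satisfy the same $c$-relations} if, for all $a \in M$ and all $\zeta \in k$ with $\zeta^c = 1$, one has $u(a) = \zeta$ if and only if $u'(a) = \zeta$.
\end{definition}

For $c = 1$ this says that $u$ and $u'$ have the same kernel.

\begin{proposition}\label{prp rigidity}
Let $\calA$ be a $c$-twistable family.
\begin{enumerate}
\item If $u, u' \in \bbT(k)$ satisfy the same $c$-relations, then $u \sim u'$.
\item There exists a finite set of torsion cosets in $\bbT_k$ such that $[u]$ depends only on which of them contain $u$.
\item The number of equivalence classes in $\bbT(k)$ is bounded independently of $k$.
\end{enumerate}
\end{proposition}

\begin{proof}\
\begin{enumerate}
\item The homomorphisms $u$ and $u'$ have the same kernel. Hence $M_u = M_{u'}$, and $u(M_u)$ and $u'(M_u)$ are the same cyclic subgroup of $k^\times$, say of order $n$. The automorphism $u(a) \mapsto u'(a)$ of this group is the $b$-th power map for some $b$ prime to $n$. It fixes the elements of order dividing $c$, so $b \equiv 1 \bmod \gcd(n,c)$. By the Chinese remainder theorem there exists a positive integer $m$ with $m \equiv b \bmod n$ and $m \equiv 1 \bmod c$, which is prime to the integer $n_0$ of lemma \ref{lem powers}. Then $u \sim u^m$ by lemma \ref{lem powers}. Also $Z(u^m) = Z(u')$, so $u^m \sim u'$ by lemma \ref{lem dense}.

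\item Apply lemma \ref{lem strata} to $\bbT_k$, then to each of the resulting cosets, and so on. Dimensions drop at each step, so we obtain a finite set of torsion cosets. If $Z$ is minimal among those containing $u$, then $u \in Z - \bigcup_i Z_i$, and this determines $[u]$.

\item For each $r$, the assertion that there are at most $r$ classes is a first-order sentence in the language of rings. So its validity in $k$ depends only on the characteristic, and if it holds in characteristic $0$ then it holds in all but finitely many characteristics. By (2), in each characteristic it holds for some $r$.
\end{enumerate}
\end{proof}

\section{The main results}

We now return to Hecke algebras.

\subsection{Twisting the parameters}

Let $R$ be a profinite ring. Since $H_R(u)$ is free of finite rank over $R$, its group of units is profinite. Hence the map from $B$ extends to a continuous homomorphism $$\rho_u : \wh{B} \to H_R(u)^\times.$$

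\begin{theorem}\label{thm twist}
Let $R$ be a profinite ring, let $\sigma \in \Gal_K$ and let $\lambda := \chi(\sigma)$. There exists a unique isomorphism of $R$-algebras $$\phi_\sigma : H_R(u^\lambda) \xrightarrow{\sim} H_R(u)$$ such that $\phi_\sigma \circ \rho_{u^\lambda} = \rho_u \circ \sigma$. In particular, $H_R(u^\lambda) \cong H_R(u)$ for every $\lambda \in \Lambda_c$.
\end{theorem}

\begin{proof}
Consider the homomorphism $R[B] \to H_R(u)$ given by $b \mapsto \rho_u(\sigma(b))$. Write $T := \rho_u(\gamma_C)$. By lemma \ref{lem meridian}, the image of $\gamma_C$ is conjugate to $T^\lambda$. So the homomorphism factors through $H_R(u^\lambda)$ provided that $$\prod_j (T^\lambda - u_{C,j}^\lambda) = 0.$$ This can be checked modulo every open ideal of $R$, so we may assume that $R$ is finite. Then there is a positive integer $m$ such that $T^\lambda = T^m$ and $u^\lambda = u^m$. The polynomial $\prod_j (z^m - u_{C,j}^m) \in R[z]$ is divisible by $\prod_j (z - u_{C,j})$, and therefore it vanishes at $T$.

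\medskip

We have constructed a homomorphism $\phi_\sigma$. It is $R$-linear, hence continuous. So the identity $\phi_\sigma \circ \rho_{u^\lambda} = \rho_u \circ \sigma$, which holds on $B$, holds on $\wh{B}$. The same construction for $\sigma^{-1}$ gives a homomorphism $H_R(u) \to H_R(u^\lambda)$. Both compositions fix the image of $B$, so they are the identity maps.
\end{proof}

\begin{corollary}\label{cor closed subgroup}
Let $W$ be a finite Coxeter group and $R$ a profinite ring. If $q, q' \in R^\times$ generate the same closed subgroup, then $H_R(W,q) \cong H_R(W,q')$.
\end{corollary}

\begin{proof}
Two topological generators of a procyclic group satisfy $q' = q^\lambda$ for some $\lambda \in \wh{\bbZ}^\times$. Also $(-1)^\lambda = -1$.
\end{proof}

\subsection{Hecke algebras over a field}

\begin{theorem}\label{thm fields}
Let $W$ be a finite complex reflection group and $k$ an algebraically closed field.
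\begin{enumerate}
\item If two tuples of parameters $u$ and $u'$ satisfy the same $c$-relations\footnote{See definition \ref{def relations}. Here $M$ is the group of Laurent monomials in the parameters.}, then $H_k(u) \cong H_k(u')$.
\item There exists a finite set of torsion cosets in the torus of parameters such that the isomorphism class of $H_k(u)$ depends only on which of them contain $u$.
\item The number of isomorphism classes of algebras $H_k(u)$ is bounded by a constant depending only on $W$.
\end{enumerate}
If $W$ is a Coxeter group, the same holds for the algebras $H_k(W,q)$ and the tuples $q = (q_C)$, with $c = 1$. In particular, for equal parameters, $H_k(W,q)$ depends only on the order of $q$ in $k^\times$.
\end{theorem}

\begin{proof}
By theorem \ref{thm twist}, applied to finite fields, both families are $c$-twistable. Apply proposition \ref{prp rigidity}.
\end{proof}

\begin{corollary}\label{cor prime field}
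Let $W$ be a finite Coxeter group and $k$ an algebraically closed field of characteristic $p > 0$. For all parameters $q$, the algebra $H_k(W,q)$ is obtained by extension of scalars from an $\bbF_p$-algebra.
\end{corollary}

\begin{proof}
The Frobenius of $k$ induces a semilinear ring isomorphism $H_k(W,q) \to H_k(W,q^p)$. The tuples $q$ and $q^p$ satisfy the same $1$-relations. So by theorem \ref{thm fields}, the ring $H_k(W,q)$ has a Frobenius-semilinear automorphism. By Lang's theorem for the general linear group, its fixed points are an $\bbF_p$-form.
\end{proof}

\subsection{Schur algebras}

For a Weyl group $W$, denote $H := H_R(W,q)$ and $$N_I(q) := H \underset{H_R(W_I,q)}{\otimes} R, \qquad S_R(W,q) := \End_H \Big( \bigoplus_{I \subset \Sigma} N_I(q) \Big),$$ where the tensor product is formed via $\epsilon_q$. We call $S_R(W,q)$ the \emph{$q$-Schur algebra} of $W$.

\medskip

A direct calculation shows that $h = \sum_w h_w T_w \in H$ satisfies
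\begin{equation}\label{eq eigen}
T_s h = \epsilon_q(T_s) h \iff h_{sw} = h_w \textnormal{ for all } w \in W.
\end{equation}
Identifying $N_J(q)$ with $H \cdot \sum_{w \in W_J} T_w$, one sees that $\textnormal{Hom}_H(N_I(q), N_J(q))$ has a basis consisting of the sums of the $T_w$ over the $(W_I,W_J)$-double cosets. So $S_R(W,q)$ is free over $R$, and its formation commutes with base change.

\begin{proposition}\label{prp schur}
Let $W$ be a Weyl group. For a profinite ring $R$ and $\lambda \in \wh{\bbZ}^\times$, one has $S_R(W,q^\lambda) \cong S_R(W,q)$. Consequently, theorem \ref{thm fields} holds for the algebras $S_k(W,q)$.
\end{proposition}

\begin{proof}
Choose $\sigma$ with $\chi(\sigma) = \lambda$. By lemma \ref{lem meridian} one has $\epsilon_q \circ \phi_\sigma = \epsilon_{q^\lambda}$. A parabolic subalgebra is closed, so it is the span of the image of $\bar{B}_I$. Hence, by lemma \ref{lem parabolic}, there exists a unit $g \in H$ such that $$\phi_\sigma \big( H_R(W_I,q^\lambda) \big) = g \, H_R(W_I,q) \, g^{-1}.$$ Now $N_I(q) = H / H \mathfrak{a}$, where $\mathfrak{a}$ is the kernel of $\epsilon_q$ on $H_R(W_I,q)$. So $\phi_\sigma$ transports $N_I(q^\lambda)$ to $H / H \mathfrak{a} g^{-1}$, which is isomorphic to $N_I(q)$. This gives the first assertion, and the second follows by proposition \ref{prp rigidity}.
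\end{proof}

\subsection{The integral deformation theorem}

For a prime $\ell$ we denote $$r_\ell := \frac{\ell}{(\ell-1)^2} \ \textnormal{ if } \ell \textnormal{ is odd}, \qquad r_2 := \frac{5}{2}.$$

\begin{theorem}\label{thm tits}
Suppose that $W$ is realized by matrices with entries in $\bbQ(\mu_f)$, where $f$ is prime to $\ell$ (for a Weyl group this is no restriction). Let $\calO$ be the ring of integers of a finite extension of $\bbQ_\ell$, containing a primitive $e_C$-th root of unity $\zeta_C$ for every $C$. If the parameters $u_{C,j} \in \calO$ satisfy $$v(u_{C,j} - \zeta_C^j) > r_\ell$$ for all $C$ and $j$, then $H_\calO(u) \cong \calO W$.
\end{theorem}

\begin{proof}
See section \ref{sec proof}.
\end{proof}

\begin{corollary}\label{cor tits}
Let $W$ be a Weyl group, and let $q_C \in \bbZ_\ell$ be congruent to $1$ modulo $\ell$ (modulo $8$, if $\ell = 2$). Then $H_{\bbZ_\ell}(W,q) \cong \bbZ_\ell W$.
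\end{corollary}

\begin{proof}
One has $r_\ell \leq 3/4$ for odd $\ell$, and $r_2 < 3$.
\end{proof}

\begin{remark}
The constant $r_\ell$ cannot be replaced by one smaller than $1/(\ell-1)$. Indeed, a primitive $\ell$-th root of unity $q$ satisfies $v(q-1) = 1/(\ell-1)$, and the Hecke algebra of the symmetric group $S_\ell$ at $q$ is not semisimple over $\bbQ_\ell(q)$. We do not know the optimal constant. In particular, we leave open whether corollary \ref{cor tits} holds for $\ell = 2$ and $q \equiv 5 \bmod 8$.
\end{remark}

\section{The classification of $\ell$-adic parameters}

As an application, we show that for odd $\ell$ and equal parameters, corollaries \ref{cor closed subgroup} and \ref{cor tits} account for all the isomorphisms over $\bbZ_\ell$ which hold for every Weyl group.

\subsection{Statement}

Denote $[n]_q := 1 + q + \ldots + q^{n-1}$ and $[n]_q! := [1]_q \cdots [n]_q$.

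\begin{proposition}\label{prp classification}
Let $\ell$ be odd and let $q, q' \in \bbZ_\ell^\times$. The following are equivalent:
\begin{enumerate}
\item $H_{\bbZ_\ell}(W,q) \cong H_{\bbZ_\ell}(W,q')$ for every Weyl group $W$.
\item For every $n$, the elements $[n]_q!$ and $[n]_{q'}!$ generate the same ideal of $\bbZ_\ell$.
\item The elements $q$ and $q'$ generate the same closed subgroup of $\bbZ_\ell^\times$, or both are congruent to $1$ modulo $\ell$.
\end{enumerate}
\end{proposition}

\subsection{An invariant of the algebra}

\begin{lemma}\label{lem invariant}
Let $H := H_{\bbZ_\ell}(S_n,q)$, and let $\epsilon : H \to \bbZ_\ell$ be any algebra homomorphism. The image under $\epsilon$ of $$\{ h \in H \ | \ ah = \epsilon(a)h \textnormal{ for all } a \in H \}$$ is the ideal generated by $[n]_q!$.
\end{lemma}

\begin{proof}
The generators $T_s$ are conjugate, so $\epsilon$ sends all of them to $q$ or all of them to $-1$. These two possibilities are exchanged by the automorphism $T_s \mapsto -qT_s^{-1}$, so we may assume that $\epsilon = \epsilon_q$. By \eqref{eq eigen}, the module in question is spanned by $\sum_w T_w$, and $\epsilon_q$ sends this element to $[n]_q!$.
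\end{proof}

\begin{proof}[Proof (of proposition \ref{prp classification}).]
Lemma \ref{lem invariant} shows that (1) implies (2). Corollaries \ref{cor closed subgroup} and \ref{cor tits} show that (3) implies (1).

\medskip

Assume (2), and let $e$ be the smallest $n$ for which $[n]_q!$ is not a unit. It is the same for $q$ and for $q'$. If $q \equiv 1 \bmod \ell$ then $e = \ell$, and otherwise $e$ is the order of $q$ modulo $\ell$, which is smaller than $\ell$. So if $e = \ell$, both $q$ and $q'$ are congruent to $1$. If $e < \ell$, then $[e]_q!$ generates the ideal $\mathfrak{b} := (q^e - 1)\bbZ_\ell$, and the closed subgroup generated by $q$ is $\mu_e \times (1 + \mathfrak{b})$. The same description applies to $q'$.
\end{proof}

\section{Proof of theorem \ref{thm tits}}\label{sec proof}

We let one Galois element act on the formal Hecke algebra, recover the group algebra as its fixed points, and check that the resulting power series converge at the given parameters.

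\subsection{An automorphism of the formal Hecke algebra}

We take $K = \bbQ(\mu_f)$, and we choose the $K$-structure and the base point as in lemma \ref{lem trivial on W}. Since $f$ is prime to $\ell$, the $\ell$-adic component of $\chi$ maps $\Gal_K$ onto $\bbZ_\ell^\times$. We fix $\sigma \in \Gal_K$ such that the $\ell$-adic component $\nu$ of $\lambda := \chi(\sigma)$ is a topological generator of $\bbZ_\ell^\times$ if $\ell$ is odd, and equals $3$ if $\ell = 2$. The field $K$ contains the determinants of the reflections, so $\lambda \equiv 1 \bmod e_C$ for every $C$.

\medskip

Let $F$ be the fraction field of $\calO$. Consider the profinite ring $A := \calO[[t]]$ of power series in variables $t = (t_{C,j})$, and the ideal $J \subset A$ generated by the variables. We set $$\mathbf{u}_{C,j} := \zeta_C^j (1 + t_{C,j}), \qquad \calH := H_A(\mathbf{u}).$$ Modulo $J$ the Hecke relations become $\gamma_C^{e_C} = 1$, so $\calH/J\calH = \calO W$.

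\medskip

Let $\alpha$ be the continuous $\calO$-automorphism of $A$ given by $1 + t_{C,j} \mapsto (1 + t_{C,j})^\nu$. Then $\alpha(\mathbf{u}) = \mathbf{u}^\lambda$. Applying $\alpha$ to coefficients thus gives a ring isomorphism $H_A(\mathbf{u}) \to H_A(\mathbf{u}^\lambda)$. Composing it with the isomorphism $\phi_\sigma$ of theorem \ref{thm twist}, we obtain an $\alpha$-semilinear ring automorphism $$\theta : \calH \to \calH.$$ It is $\calO$-linear, and it preserves the ideals $J^n \calH$.

\begin{lemma}\label{lem graded}
The automorphism $\theta$ acts on $J^n\calH / J^{n+1}\calH$ as multiplication by $\nu^n$.
\end{lemma}

\begin{proof}
For $b \in B$ one has $\theta(\rho_{\mathbf{u}}(b)) = \rho_{\mathbf{u}}(\sigma(b))$. So $\theta$ is the identity on $\calH/J\calH$, by lemma \ref{lem trivial on W}. Since $\calH$ is free over $A$, one has $$J^n\calH / J^{n+1}\calH \cong (J^n/J^{n+1}) \otimes_\calO \calO W,$$ and $\alpha$ acts on the first factor by $\nu^n$.
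\end{proof}

\subsection{Bounding the denominators}

\begin{lemma}\label{lem denominators}
For every $n \geq 0$ one has $\sum_{i=1}^n v(\nu^i - 1) \leq r_\ell \cdot n$.
\end{lemma}

\begin{proof}
Let $\ell$ be odd. Then $v(\nu^i - 1)$ equals $1 + v(i)$ if $\ell - 1$ divides $i$, and is zero otherwise. With $d := \lfloor n/(\ell-1) \rfloor$, the sum equals $$d + v(d!) \leq d \cdot \frac{\ell}{\ell - 1} \leq r_\ell \cdot n.$$ Let $\ell = 2$. Then $v(3^i - 1)$ equals $1$ for odd $i$ and $2 + v(i)$ for even $i$. With $d := \lfloor n/2 \rfloor$, the sum equals $(n - d) + 3d + v(d!) \leq n + 3d \leq 5n/2$.
\end{proof}

Let $A' \subset F[[t]]$ consist of the series in which, for every $n$, the coefficients of the monomials of degree $n$ have valuation at least $-r_\ell \cdot n$. This is a subring containing $A$.

\begin{lemma}\label{lem section}
There exists a homomorphism of $\calO$-algebras $\iota : \calO W \to \calH \otimes_A A'$ which specializes to the identity at $t = 0$.
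\end{lemma}

\begin{proof}
Denote $\calH_n := (\calH / J^{n+1}\calH) \otimes_\calO F$. By lemma \ref{lem graded}, the operator $\prod_{i=0}^n (\theta - \nu^i)$ is zero on $\calH_n$. Since $\nu^i \neq 1$ for $i \geq 1$, we can form $$P_n := \prod_{i=1}^n \frac{\theta - \nu^i}{1 - \nu^i}.$$ This operator takes values in the subalgebra of fixed points $\calH_n^\theta$, and it induces the identity on $\calH_0 = FW$. So $\calH_n^\theta \to FW$ is surjective. It is also injective, because $\theta - 1$ is invertible on $J\calH_n$ by lemma \ref{lem graded}. The inverse isomorphisms are compatible as $n$ varies, and they give an algebra homomorphism $$\iota : FW \to \varprojlim \calH_n = \calH \otimes_A F[[t]].$$

\medskip

Let $a \in \calO W$, and let $\wt{a} \in \calH$ be a lift of $a$. The image of $\iota(a)$ in $\calH_n$ is $P_n(\wt{a})$. The numerator of $P_n$ preserves $\calH$. So, by lemma \ref{lem denominators}, the coordinates of $\iota(a)$ in a fixed $A$-basis of $\calH$ have coefficients of valuation at least $-r_\ell \cdot n$ in degree $n$. This holds for all $n$, so $\iota(a) \in \calH \otimes_A A'$.
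\end{proof}

\subsection{Specialization}

Write the given parameters as $u_{C,j} = \zeta_C^j (1 + \tau_{C,j})$, and choose $\delta > 0$ such that $v(\tau_{C,j}) \geq r_\ell + \delta$ for all $C$ and $j$. For a series $g \in A'$, the terms of degree $n$ in $g(\tau)$ have valuation at least $\delta n$. So evaluation at $\tau$ is a ring homomorphism $A' \to \calO$, and $g(\tau) \equiv g(0)$ modulo the maximal ideal $\mathfrak{m}$ of $\calO$.

\medskip

Composing $\iota$ with this evaluation, we obtain a homomorphism of $\calO$-algebras $$\calO W \to H_\calO(u).$$ Modulo $\mathfrak{m}$ it is the identity map of $(\calO/\mathfrak{m}) W$. Both algebras are free of rank $|W|$ over $\calO$, so it is an isomorphism by Nakayama's lemma. This proves theorem \ref{thm tits}.

\end{document}
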